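\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
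\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\title{Absolute Poincar\'e duality at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove absolute purity and absolute Poincar\'e duality for all regular schemes, with finite coefficients whose order need not be invertible.
We also prove Artin--Verdier duality, in every weight, for all regular schemes proper and flat over $\Z$.
\end{abstract}

\maketitle

\setlength{\parindent}{0em}
\parskip 0.6em

Let $\Lambda=\Z/n\Z$ for an integer $n\ge1$.
Regular schemes are assumed noetherian, all functors are derived, and $f$ is separated of finite type whenever $f_!$ or $f^!$ appears.
We start from the duality statement in the main theorem of Khan \cite{Khan}.

\begin{thm}[Absolute Poincar\'e duality]\label{thm:khan}
Let $f:X\to Y$ be a morphism of regular schemes, of relative virtual dimension $d$.
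If $n$ is invertible on $Y$, there is a canonical isomorphism $\Lambda(d)[2d]\simeq f^!\Lambda$.
\end{thm}

Khan obtains this from a trace formalism and Gabber's absolute purity theorem \cite[Exp.~XVI, Thm.~3.1.1]{ILO}.
Our aim is to remove the hypothesis on $n$.

For any scheme $X$ and $r\in\Z$, let $\Lambda(r)$ be the sum, over the prime powers $p^m$ exactly dividing $n$, of the syntomic complexes $\Z/p^m(r)$ of Bhatt--Lurie \cite[\S 8]{BL} on the small \'etale site.
Recall that $\Z/p^m(r)$ is $\mu_{p^m}^{\otimes r}$ where $p$ is invertible, and $W_m\Omega^r_{\log}[-r]$ on regular $\F_p$-schemes.
Put
\[
\delta(x)=\dim\sO_{X,x}+\dim_{k(x)}\Omega^1_{k(x)},\qquad \delta(X)=\sup_x\delta(x),
\]
where $x$ runs over the points at which $n$ is not invertible.
Thus $\delta(X)=-\infty$ if $n$ is invertible on $X$, and $\delta(X)\le\dim X$ if $X$ is of finite type over $\Z$.

\begin{thmX}\label{thm:A}
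Let $n$ be arbitrary.
For every morphism $f:X\to Y$ of regular schemes, of relative virtual dimension $d$, and every $r\in\Z$, there are canonical, mutually transposed morphisms
\[
\tr_f:f_!\Lambda(r+d)[2d]\to\Lambda(r),\qquad \gys_f:\Lambda(r+d)[2d]\to f^!\Lambda(r)
\]
with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{A:fun} \emph{Functoriality.} They are compatible with identities and composition.
\item\label{A:bc} \emph{Transverse base change.} Let $g:X'\to Y'$ be a Tor-independent base change of $f$ along any $q:Y'\to Y$, with $X'$ and $Y'$ regular. Then $q^*(\tr_f)$ and $\tr_g$ commute with the pull-back maps on $\Lambda(\ast)$.
\item\label{A:dual} \emph{Duality.} If $r\ge\delta(Y)$, then $\gys_f$ is an isomorphism.
\item\label{A:pure} \emph{Purity in all weights.} If $f$ is a closed immersion of codimension $c$, the cone of $\gys_f:\Lambda(r-c)[-2c]\to f^!\Lambda(r)$ lies in degrees $>r+c$.
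\item\label{A:khan} If $n$ is invertible on $Y$, then $\tr_f$ is the $r$-th twist of the trace of \cite{Khan}.
\end{enumerate}
\end{thmX}

The bounds in \ref{A:dual} and \ref{A:pure} are both optimal (\S\ref{sec:rem}).
In particular, duality of sheaves can fail in weights below $\delta(Y)$.
Duality of cohomology groups nevertheless holds in every weight.
Write $\HH_c$ for compactly supported cohomology over $\Z$, modified at the real place as in \cite[II, \S 2]{ADT}, so that $\HH^3_c(\Spec\Z,\Lambda(1))=\Lambda$.

\begin{thmX}\label{thm:B}
Let $X$ be a regular scheme of pure dimension $d$, proper and flat over $\Z$.
For all $n$, $q$ and $r$, cup product and trace give a perfect pairing of finite groups
\[
\HH^q_c(X,\Lambda(r))\times\HH^{2d+1-q}(X,\Lambda(d-r))\to\Lambda.
\]
\end{thmX}

\begin{rem}
Here are two special cases of Theorem~\ref{thm:A}.
\begin{enumerate}[label=(\roman*)]
\item If $X$ is regular of pure dimension $d$ and $f:X\to\Spec\Z$ is separated of finite type, then $f^!\Lambda(1)[2]\simeq\Lambda(d)[2d]$.
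\item If $i:Z\to X$ is a closed immersion of regular schemes of codimension $c$, and $Z$ has characteristic $p$, then
\[ W_m\Omega^{r-c}_{Z,\log}[-r-c]\simeq\tau^{\le r+c}\,i^!\,\Z/p^m(r). \]
This is the purity axiom T3 of \cite[Thm.~1.1.1]{Sato}.
\end{enumerate}
\end{rem}

\begin{rem}
The closest earlier work is that of Sato \cite{Sato}.
He constructed traces and proved purity and arithmetic duality for schemes with \emph{smooth or semistable reduction} over a Dedekind ring with perfect residue fields at $p$ (a ring of integers, for arithmetic duality).
Bhatt--Mathew \cite{BM} identified his complexes with the syntomic ones.
For all regular flat $\Z$-schemes, their Theorem~1.8 gives the vanishing of local cohomology along the special fibre in degrees $\le r$.
For characteristic $p$ see Milne \cite{Milne} and Shiho \cite{Shiho}, and for vanishing theorems in weights $\le1$ see \cite{Ces,CS}.
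The complex $f^!\Lambda(1)$ over $\Z$ was described by means of Kato complexes and cycles in \cite{JSS,Geisser}.
Prismatic duality theorems for smooth morphisms and for $\Z_p$ are in \cite{Tang,Bhatt,Kipp}.
Syntomic Gysin maps for regular immersions are due to Tang \cite{Tang,Tang2}.
What is new here is purity and duality with no condition on the special fibre.
Gabber's theorem is an input at the points where $p$ is invertible.
\end{rem}

The proofs rest on a filtration of local syntomic cohomology by order of pole.
Its graded pieces depend only on the tangent space at the closed point, which has characteristic $p$ however ramified the local ring is.

\section{Syntomic complexes}

We may treat one prime at a time, so let $n=p^m$.
For a ring $B$, consider its absolute prismatic cohomology, with Breuil--Kisin twists and Nygaard filtration \cite{BL}, and put
\[
\sA^{i,j}=(\Fil^i_N\Prism_B\{j\})/p,\qquad \sN^{i,j}=(\gr^i_N\Prism_B\{j\})/p,\qquad \sD^j=\Prism_B\{j\}/p
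\]
for $i,j\in\Z$. All quotients are derived.
These form Zariski sheaves of (bi)graded $E_\infty$-algebras.
The transition maps of the filtration are given by an element $t$ of bidegree $(-1,0)$, so $\sN=\sA/t$ and $\sA[1/t]^{i,j}=\sD^j$.
The $B/p$-module $\sN^{i,j}$ vanishes for $i<0$ and is independent of $j$, which we omit.
For a homogeneous element $a$ write $\Gamma_aM=\Fib(M\to M[1/a])$.
We abbreviate $\RG(\Spec B,\Lambda(r))$ to $\Lambda(r)(B)$, and indicate supports by subscripts.
We use the following facts.

\begin{enumerate}[label=(S\arabic*),itemsep=0.4em]
\item\label{S:eq} The equalizer $\sS^r$ of the multiplicative maps $\can,\varphi:\sA^{r,r}\to\sD^r$ is the cohomology of the restriction of $\Z/p(r)$ to the locus $p=0$. It vanishes for $r<0$. The functor $\Lambda(r)(-)$ commutes with filtered colimits and is coconnective on regular rings \cite[\S\S 7.4, 8.4]{BL}, \cite[\S 1.1]{BM}.

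\item\label{S:v} There is a class $v\in\HH^0(\sS^{p-1}(\Z))$ whose image in $\sA$ is $tu$, with $u$ of bidegree $(p,p-1)$. It generates the Hodge--Tate ideal, so $\sD^j/v=\overline\Prism_B\{j\}/p$. The Frobenius extends to a ring map $\varphi:\sA\to\sD$ with $\varphi(t)=v$ and $\varphi(u)=1$, and it induces $\sN[1/u]\simeq\sD/v$. See \cite[Prop.~2.6 and \S 2.2]{BM}, where $v,u$ are called $v_1,\tilde\theta$.

\item\label{S:et} The fibre of $\Z/p(r)(B)\to\Z/p(r)(B[1/p])$ is $(\Gamma_v\sS)^r(B)$ \cite[Thm.~5.1]{BM}.

\item\label{S:fil} The complex $\sN^i$ has a finite filtration, and $\sD^j/v$ an exhaustive increasing filtration indexed by $\mathbf N$, whose graded pieces are shifts of the complexes $(\wedge^qL_{B/\Z})/p$. These filtrations are functorial and $B$-linear \cite[\S\S 4.7, 5.5]{BL}.

\item\label{S:pb} The projective bundle formula holds for $\sA$ and for $\Lambda(\ast)$, with $h=c_1(\sO(1))$ \cite[\S 9.1]{BL}.

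\item\label{S:rig} If $B\to B'$ is a surjection of strictly henselian local rings of residue characteristic $p$, then $\Lambda(r)(B)$ and the fibre of $\Lambda(r)(B)\to\Lambda(r)(B')$ lie in degrees $\le r$ \cite[Thms.~5.1, 5.2]{AMMN}.

\item\label{S:compl} If $B$ is regular, then $\sA(B)$ is $t$-complete \cite[Thm.~4.15]{BM}.

\item\label{S:p} If $B$ is a filtered colimit of smooth $\F_p$-algebras, then $v=0$ and $\sD^r=\Omega^\bullet_B$. The map $\varphi:\sA^{r,r}\to\sD^r$ factors through $\gr^r_N\Prism_B\simeq\tau^{\le r}\Omega_B^\bullet$, and the fibre of $\sA^{r,r}\to\gr_N^r\Prism_B$ is $\Omega_B^{\ge r+1}$ \cite[\S 8.1]{BMS}.
\end{enumerate}

In the situation of \ref{S:p}, the complex $\Phi^r=\Fib(\varphi:\sA^{r,r}\to\sD^r)$ therefore sits in an exact triangle
\begin{equation}\label{eq:Phi}
\Omega_B^{\ge r+1}\to\Phi^r(B)\to(\tau^{>r}\Omega^\bullet_B)[-1].
\end{equation}

Call a functor $B\mapsto F(B)$, with values in $\Prism_B$-modules, \emph{admissible} if it is built from the $\sN^i$ and $\sD^j/v$ by shifts, extensions and filtered colimits.
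The components of $\Gamma_v\sD$, $\Gamma_t\sA$, $\Gamma_u\Gamma_t\sA$ and $\Gamma_u\sN$ are admissible.
So are those of $\Gamma_v\sA$, by the triangle $\Gamma_t\sA\to\Gamma_v\sA\to\Gamma_v\sA[1/t]$.

Let $P$ be the monoid ring over $\Z$ of a uniquely $p$-divisible commutative monoid, with its usual Frobenius lift $\varphi_P$.
Since $L_{P/\Z}/p=0$, a map from $P$ to the Hodge--Tate quotient of a prism lifts uniquely to the prism, compatibly with Frobenius.
This gives a ring map $P\to\HH^0(\Prism_P)\to\Prism_P$.
Hence $\Prism_B$ is a $P$-algebra, functorially in the $P$-algebra $B$ and in $P$, and $\varphi$ is $\varphi_P$-semilinear.
The resulting action of $P$ on $\sD^j/v$ is through $P\to B$.
The action on $\sN^i$ is through the composite of $P\to B$ with $\varphi_P$.

\begin{lem}\label{lem:bc}
Let $P\to P'$ be a homomorphism of such rings commuting with the Frobenius lifts.
For $F$ admissible and $B$ a $P$-algebra, $F(B)\otimes_PP'\simeq F(B\otimes_PP')$.
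\end{lem}
\begin{proof}
By \ref{S:fil} we reduce to $(\wedge^qL_{B/\Z})/p$ with one of the two actions.
For the first action the claim follows from $L_{P'/P}/p=0$.
The second case follows from the first, since $\varphi_P$ and $\varphi_{P'}$ are automorphisms.
\end{proof}

\section{Deformation to the normal cone}\label{sec:def}

Let $(R,\m,k)$ be a regular local ring of dimension $c$ and residue characteristic $p$.
Let $e=\dim_k\Omega^1_k\le\infty$, and choose regular parameters $x_1,\dots,x_c$.
Since $\Lambda(1)=\mathbf G_m\otimes\Lambda[-1]$, a Cartier divisor $\{x=0\}$ has a class $\cl(x)$ in $\HH^2$ of $\Lambda(1)$ with supports in the divisor.

\begin{thm}\label{thm:local}
The class $\cl(x_1)\cdots\cl(x_c)$ is independent of the parameters.
Multiplication by it factors as
\[
\Lambda(r-c)(R)[-2c]\to\Lambda(r-c)(k)[-2c]\xrightarrow{\gamma}\Lambda(r)_\m(R),
\]
where the cone of $\gamma$ lies in degrees $>r+c$.
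This cone vanishes if $r\ge c+e$.
It has nonzero $\HH^{r+c+1}$ if $c\ge1$ and $c-1\le r<c+e$.
\end{thm}

The filtration we use is a variant of the filtered prismatic cohomology of \cite{AKN}, and the treatment of its bottom piece follows the idea of Tang's construction of cycle classes \cite{Tang}.
Playing Frobenius against the order of a pole is classical in characteristic $p$; a similar argument for the Hodge--Tate divisor is in \cite[\S 5]{BM}.

Put $P=\Z[s^{1/p^\infty}]$ and
\[
\sR_0=R[s,\m/s]=R[s,T_1,\dots,T_c]/(sT_i-x_i),\qquad \sR=\sR_0\otimes_{\Z[s]}P.
\]
Grade these by $\deg s=1$ and $\deg T_i=-1$, so that the diagonalizable group $G$ with character group $\Z[1/p]$ acts.
Consider the two maps $P\to\Z$ which send all roots of $s$ to $1$, respectively to $0$.
The corresponding fibres of $\sR$ are $R$ and $k[T]=k[T_1,\dots,T_c]$.
The locus $T=0$ is $G$-stable, independent of the parameters, and contained in the locus $p=0$.

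Let $F$ be admissible.
By Lemma~\ref{lem:bc}, the values of $F_T$ on the action groupoid $G^\bullet\times\Spec\sR$ form a cartesian module over $G^\bullet\times\Spec P$.
In other words $F_T(\sR)=\bigoplus_aM_a$ is a $\Z[1/p]$-graded $P$-module.
We view it as a diagram indexed by the ordered set $\Z[1/p]$, with transition maps the powers of $s$.
Its degree zero part is the totalization
\[ F_T(\sR)^G:=\operatorname{Tot}F_T(G^\bullet\times\Spec\sR). \]
We use the same notation for other schemes with $G$-action, and also define $(-)^G$ by this formula for $F=\Lambda(r)$.

\begin{lem}\label{lem:fil}
We have $M_a=0$ for $a<0$, and $M_a\to M_b$ is invertible if $\lfloor pa\rfloor=\lfloor pb\rfloor$.
For $F=(\Gamma_v\sD)^j$ it is invertible if $\lfloor a\rfloor=\lfloor b\rfloor$.
Moreover
\[
\varinjlim_aM_a\simeq F_\m(R),\qquad M_a/M_{a-1/p}\simeq F_T(k[T])_a\quad(a\in\tfrac1p\Z).
\]
In particular $F_T(\sR)^G\simeq F_T(k[T])^G$.
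\end{lem}
\begin{proof}
For the first two sentences it suffices, by \ref{S:fil}, to treat $F=(\wedge^qL_{-/\Z})/p$.
Twisting the action of $P$ by $\varphi_P$ only divides degrees by $p$, and this twist does not occur for $\Gamma_v\sD$.
For the untwisted action, $F_T(\sR)$ is the base change to $P/p$ of the $\Z$-graded $\Z[s]$-module $\RG_T(\wedge^qL_{\sR_0/\Z[s]})$.
So $M_a$ depends only on $\lfloor a\rfloor$.

As $\sR_0=R\otimes_{\Z[x]}\Z[s,T]$, there is a triangle
\[
\textstyle\bigoplus_i\sR_0\,dT_i\to L_{\sR_0/\Z[s]}\to L_{R/\Z[x]}\otimes_R\sR_0.
\]
Hence $\wedge^qL_{\sR_0/\Z[s]}$ has a finite filtration with pieces
\begin{equation}\label{eq:pieces}
(\wedge^{q-|I|}L_{R/\Z[x]})\otimes_R\sR_0\,dT_I,\qquad I\subseteq\{1,\dots,c\}.
\end{equation}
The sequence $T$ is regular with quotient $k[s]$.
So $\RG_T(\sR_0)[c]$ is filtered by the modules $k[s]T^{-\alpha}$ with all $\alpha_i\ge1$, and has internal degrees $\ge c$.
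Since $\deg dT_I\ge-c$, we get $M_a=0$ for $a<0$.

Finally apply Lemma~\ref{lem:bc} to the two maps $P\to\Z$.
The fibres of $\bigoplus M_a$ are $\varinjlim M_a$ and $\bigoplus_aM_a/\varinjlim_{b<a}M_b$.
\end{proof}

The divisors $T_i=0$ are $G$-stable, so they define a class $\xi=\cl(T_1)\cdots\cl(T_c)$ in $\HH^{2c}$ of $\Lambda(c)_T(\sR)^G$.

\begin{lem}\label{lem:thom}
Multiplication by $\xi$ gives isomorphisms
\[
\sA^{i-c,j-c}(k)[-2c]\simeq\sA^{i,j}_T(k[T])^G,\qquad \Lambda(r-c)(k)[-2c]\simeq\Lambda(r)_T(k[T])^G.
\]
The restriction of $\xi$ to $k[T]$ is independent of the parameters.
\end{lem}
\begin{proof}
On $\F_p$-algebras $\sA=\Gamma_v\sA$, which is admissible.
Compactify $\Spec k[T]$ to $\PP^c_k$, with origin $o$.
Then $\PP^c_k\smallsetminus o$ is a line bundle over the hyperplane at infinity, and $G$ scales its fibres.
For admissible $F$ we have
\[ F(\PP^c_k)^G\simeq F(\PP_k^c),\qquad F(\PP_k^c\smallsetminus o)^G\simeq F(\PP_k^{c-1}), \]
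because this holds for Hodge cohomology.
We obtain an exact triangle
\[ F_T(k[T])^G\to F(\PP_k^c)\to F(\PP_k^{c-1}). \]
By \ref{S:eq} and induction on $m$, it is also exact for $F=\Lambda(r)$.
By \ref{S:pb}, its first term maps isomorphically to the coefficient of $h^c$ in the second.
The class $\xi$ maps to $h^c$ for every choice of parameters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For supports contained in $p=0$, \ref{S:et} gives
\begin{equation}\label{eq:syn}
\Z/p(r)_T=\Fib\big(\varphi-\can:(\Gamma_v\sA)^{r,r}_T\to(\Gamma_v\sD)^r_T\big).
\end{equation}
So the last assertion of Lemma~\ref{lem:fil} holds for $\Z/p(r)$, and then for $\Lambda(r)$ by induction on $m$.
Define $\gamma$ as the composite
\[
\Lambda(r-c)(k)[-2c]\simeq\Lambda(r)_T(k[T])^G\simeq\Lambda(r)_T(\sR)^G\xrightarrow{s=1}\Lambda(r)_\m(R).
\]
All three maps are linear over $\Lambda(\ast)(R)$, since $G$ fixes $R\subset\sR$.
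They send $1$ to $\xi|_{s=1}=\cl(x_1)\cdots\cl(x_c)$.
This proves the factorization and the independence of parameters.
The map $\gamma$ is compatible with the coefficient triangles, so for the statements about its cone we may take $m=1$.

Let $(M_a)$ and $(M'_a)$ be the diagrams attached to $(\Gamma_v\sA)^{r,r}$ and $(\Gamma_v\sD)^r$.
The map $\can$ preserves degrees, while $\varphi$ is semilinear and sends $M_a$ to $M'_{pa}$.
For integers $w\ge0$ put
\[ E_w=\Fib(\varphi-\can:M_{w/p}\to M'_w), \]
where $\can$ is followed by the transition map $M'_{w/p}\to M'_w$.
By \eqref{eq:syn} and Lemma~\ref{lem:fil}, the map $E_0\to\varinjlim E_w$ is $\gamma$.

Let $w\ge1$.
We have $M'_a=M'_{\lfloor a\rfloor}$ and $\lfloor w/p\rfloor\le w-1$.
So the map of pairs $(M'_{w/p},M'_{(w-1)/p})\to(M'_w,M'_{w-1})$ factors through $(M'_{w-1},M'_{w-1})$, and $\can$ induces zero on successive quotients.
Therefore
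\[
E_w/E_{w-1}\simeq\Fib\big(\varphi:\sA^{r,r}_T(k[T])_{w/p}\to\sD^r_T(k[T])_w\big),
\]
which is a direct summand of $\Phi^r_T(k[T])$.

Each $\Omega^q_{k[T]}$ is a free $k[T]$-module, so its local cohomology is in degree $c$.
By the Cartier isomorphism the same holds for the cohomology sheaves of $\Omega^\bullet_{k[T]}$.
Thus \eqref{eq:Phi} shows that $\Phi^r_T(k[T])$ lies in degrees $\ge r+c+1$, and that
\[
\HH^{r+c+1}(\Phi_T^r(k[T]))=\ker\big(d:\HH^c_T(\Omega^{r+1}_{k[T]})\to\HH^c_T(\Omega^{r+2}_{k[T]})\big).
\]
Here forms of internal degree $w$ belong to the summand $E_w/E_{w-1}$.
If $r\ge c+e$, then $\Omega^{r+1}_{k[T]}=0$ and $\Phi^r_T(k[T])=0$.
This gives the first two statements about the cone.

If $c\ge1$ and $c-1\le r<c+e$, choose a nonzero logarithmic form $\eta\in\Omega_k^{r+1-c}$.
The closed form $T_1^{-1}\,d\log T_1\wedge\dots\wedge d\log T_c\wedge\eta$ gives a nonzero element of $\HH^{r+c+1}(E_1/E_0)$.
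This group injects into the cohomology of the cone, since all later quotients lie in degrees $\ge r+c+1$.
\end{proof}

\section{The construction}

The \emph{costalk} of a bounded below complex at a point is its local cohomology on the strict henselization.
Consider a nonzero section of the lowest nonzero cohomology sheaf $\sH^a$.
At a generic point of its support, the costalk has nonzero $\HH^a$.
So costalks detect lower bounds and isomorphisms.

For $f:X\to Y$ as in Theorem~\ref{thm:A}, put $K_f(w)=f^!\Lambda(w-d)[-2d]$.
We must construct maps $\Lambda(w)\to K_f(w)$.

\begin{lem}\label{lem:costalk}
The costalk of $K_f(w)$ at $x$ lies in degrees $\ge w+\dim\sO_{X,x}$ if $x$ has characteristic $p$, and in degrees $\ge2\dim\sO_{X,x}$ otherwise.
\end{lem}
\begin{proof}
For $f=\mathrm{id}$ this follows from Theorem~\ref{thm:local} and Gabber's theorem.
In general $f^!$ commutes with strict henselization of $Y$, because $f_!$ preserves constructibility.
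So let $Y$ be strictly local with closed point $y=f(x)$.
Let $g:W\to y$ be the closure of $x$, and $b=\dim W$.
The costalk at $x$ is the generic stalk of $g^!$ applied to the costalk of $\Lambda(w-d)[-2d]$ at $y$.
The functor $g_!$ has cohomological dimension $\le2b$, and $\le b$ in characteristic $p$ \cite[Exp.~X, Cor.~5.2]{SGA4}.
Hence $g^!$ lowers degrees by at most these amounts.
Conclude by the formula $d=\dim\sO_{X,x}-\dim\sO_{Y,y}+b$.
\end{proof}

Call a complex $K$ on $X$ \emph{$w$-bounded} if its stalks lie in degrees $\le w$ in characteristic $p$, and in degrees $\le0$ elsewhere.
By Lemma~\ref{lem:costalk} and the localization triangle for $X[1/p]$, there are then no negative extensions of $K$ by $K_f(w)$, even locally.
This has two consequences.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} Morphisms $K\to K_f(w)$ form a sheaf on $X$.
\item\label{U2} Such a morphism is determined by its composite with any $K'\to K$ whose fibre is $w$-bounded.
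\end{enumerate}
By \ref{S:rig}, these apply to $\Lambda(w)$, to the map $i^*\Lambda(w)\to\Lambda(w)$ for an immersion $i$, and to their inverse images.

\emph{Immersions.}
Let $f$ be a closed immersion of codimension $c$.
The complex $K_f(0)$ lies in degrees $\ge0$, and sections of its $\sH^0$ are determined at the generic points of $X$.
Local equations $x_1,\dots,x_c$ of $X$ give a section $\cl(x_1)\cdots\cl(x_c)$.
At a generic point this is independent of the equations: use Theorem~\ref{thm:local} in characteristic $p$, and otherwise it is Gabber's class.
So these sections glue to a class $\cl(X)$, and multiplication by it is a map $f^*\Lambda(w)\to K_f(w)$.

We claim that this map factors through $\Lambda(w)_X$.
Let $\iota$ be the inclusion of the locus $p=0$ in $X$.
The fibre $K$ of $f^*\Lambda(w)\to\Lambda(w)_X$ is supported there and lies in degrees $\le w$, so
\[ \Hom(K,K_f(w))=\Hom\big(\sH^w(\iota^*K),\sH^w(\iota^!K_f(w))\big). \]
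By Lemma~\ref{lem:costalk}, sections of the last sheaf are determined at the generic points of $X$ of characteristic $p$.
At such points the factorization is given by $\gamma$.
This proves the claim.
The factorization is unique by \ref{U2}, and we call it $\gys_f$.
For the closed point of a strictly local scheme of residue characteristic $p$, it equals $\gamma$.
The definition extends to locally closed immersions by shrinking $Y$.

\emph{Projections.}
Let $\PP$ be a product of projective spaces and $\pi:\PP_Y\to Y$ the projection.
Using \ref{S:pb}, define $\tr_\pi$ as the coefficient of the top monomial in the hyperplane classes.
It is $\Lambda(\ast)_Y$-linear, and compatible with base change and with composition of projections.

\begin{lem}\label{lem:id}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Gysin maps of immersions are compatible with composition.
\item For an immersion $X\to Y$, the two composite Gysin maps along $\PP_X\to\PP_Y\to Y$ and $\PP_X\to X\to Y$ agree.
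\item For a section $\sigma$ of $\pi$, the composite of $\gys_\sigma$ and $\gys_\pi$ is the identity.
\end{enumerate}
\end{lem}
\begin{proof}
By \ref{U1} we may work locally.
By \ref{U2} we may precompose with restriction from the ambient scheme.
In (a), both maps then become multiplication by the product of the classes of all the local equations.
In (b), they become $a\mapsto\tr_\pi(a\cdot\pi^*\cl(X))$ and $a\mapsto\tr_\pi(a)\cdot\cl(X)$, which agree by linearity.
In (c), the composite is multiplication by $\tr_\pi(\cl(\sigma(Y)))$.
This is $1$, since $\sigma(Y)$ is locally a transverse intersection of hyperplanes.
\end{proof}

\emph{The general case.}
Locally on $X$, factor $f$ as an immersion $i:X\to\PP_Y$ followed by $\pi$, and compose $\gys_i$ with $\gys_\pi$.
Given a second immersion $i':X\to\PP'_Y$, factor $(i,i')$ as $X\to\PP'_X\to(\PP\times\PP')_Y$.
By Lemma~\ref{lem:id}, its Gysin map composed with that of the projection to $\PP_Y$ is $\gys_i$.
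So $i$ and $(i,i')$ give the same map, and by symmetry so does $i'$.
By \ref{U1} the local maps glue to $\gys_f$.

\section{Proofs of the asserted properties}

Properties \ref{A:fun}, \ref{A:bc} and \ref{A:khan} are local by \ref{U1}.
For \ref{A:fun}, take factorizations $X\to\PP_Y\to Y\to\PP'_Z\to Z$.
Use Lemma~\ref{lem:id}(b) to replace the middle two arrows by $\PP_Y\to(\PP\times\PP')_Z\to\PP'_Z$, and then use Lemma~\ref{lem:id}(a).
For \ref{A:bc}, it now suffices to treat immersions.
Local equations pull back to local equations, so \ref{U2} applies.
For \ref{A:khan}, both traces are functorial, and both are Gabber's for immersions and those of \cite[Exp.~XVIII]{SGA4} for projections.

Next let $f$ be a closed immersion of codimension $c$, and $Q$ the cone of $\gys_f$.
By Gabber's theorem, $Q$ is supported in characteristic $p$.
Let $x$ be a point of characteristic $p$ and codimension $b$ in $X$.
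Let $Q_Y$ and $Q_X$ be the cones of $\gamma$ for the strict henselizations of $Y$ and $X$ at $x$, in weights $r$ and $r-c$ respectively.
By \ref{A:fun} and \ref{A:bc}, the costalk of $Q$ at $x$ is the cone of a map $Q_X[-2c]\to Q_Y$.
By Theorem~\ref{thm:local}, both terms lie in degrees $>r+c+b$, and $Q_X=0$ if $b=0$.
So the costalk lies in degrees $>r+c$, which proves \ref{A:pure}.
Both terms vanish if $r\ge\delta(f(x))$, which proves \ref{A:dual} for immersions.

The $p$-rank of a finitely generated field extension grows by the transcendence degree, so $\delta(\PP^1_Y)\le\delta(Y)+1$.
Locally $f$ is an immersion into $(\PP^1)^N_Y$ followed by $N$ projections.
It therefore remains to prove \ref{A:dual} for $\pi:\PP^1_Y\to Y$.
We check costalks above a point $y$, which we may take to be the closed point of a strictly local $Y$.
The Gysin maps of $y\to Y$ and $\PP^1_y\to\PP^1_Y$ are invertible.
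By \ref{A:fun} we are reduced to $Y=\Spec k$, with $k$ separably closed and $r\ge\delta(\Spec k)$.
We may also take $m=1$.

If $p$ is invertible in $k$, this is ordinary Poincar\'e duality.
Otherwise $r\ge e=\dim_k\Omega^1_k$, and both sides vanish unless $r=e$.
For $r=e$ we use the classical reduction to Serre duality (cf.\ \cite{Milne,Kato}).
Put $\Omega=\Omega^e_k$ and $\omega=\Omega^{e+1}_{\PP^1_k}=\Omega^1_{\PP^1/k}\otimes_k\Omega$.
The sheaves $\Z/p(e)[e]$ and $\Z/p(e+1)[e+1]$ are the fibres of $1-C$ on $\Omega$ and $\omega$, where $C$ is the Cartier operator.
The coherent trace $\RG(\PP^1_k,\omega)[1]\simeq\Omega$ sends the \v Cech class of $d\log z\wedge\eta$ to $\eta$.
So it commutes with $C$ and induces $\tr_\pi$ up to sign.

Let $g:U\to\PP^1_k$ be \'etale, with $U$ affine and connected, and let $\overline U$ be its regular compactification.
For $l\ge1$, let $J_l$ be the direct image on $\PP^1_k$ of the $l$-th power of the ideal of $\overline U\smallsetminus U$.
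Then $g_!\Z/p$ is the fibre of $1-\mathrm{Fr}$ on $J_l$.
The sheaves $\underline{\Hom}(J_l,\omega)$, with the operator $\alpha\mapsto C\circ\alpha\circ\mathrm{Fr}$, have colimit $g_*\omega_U$ with its Cartier operator.
Up to shift and sign, the map induced by $\gys_\pi$ on sections over $U$ is thus obtained from
\begin{align*}
\RG(\PP_k^1,\underline{\Hom}(J_l,\omega))[1]&\simeq\Hom_k(\RG(\PP^1_k,J_l),\Omega)\\
&\to\Hom_{\F_p}(\RG_c(U,\Z/p),\Omega)
\end{align*}
by taking fibres of $1-C$ and the colimit over $l$.

Let $V=\HH^q(\PP^1_k,J_l)$.
Since $k$ is separably closed, $1-\mathrm{Fr}$ is surjective on $V$, and its kernel is $V_0=\HH^q_c(U,\Z/p)$.
Moreover $V_0\otimes k$ injects into $V$, and $\mathrm{Fr}$ is nilpotent on the quotient.
So the last arrow above is surjective on cohomology, and $C$ is nilpotent on its kernel.
It therefore induces an isomorphism on the fibres of $1-C$.
This completes the proof of Theorem~\ref{thm:A}.

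\section{Arithmetic duality}

Let $X$ be as in Theorem~\ref{thm:B}.
In this section $Y=X\otimes\F_p$; it is a proper lci scheme of pure dimension $d-1$, possibly nonreduced.

\begin{prop}\label{prop:dual}
Let $\lambda:\RG_Y(X,\Z/p(d))\to\F_p[-2d-1]$ be nonzero on $\HH^{2d+1}_x(X,\Z/p(d))$ for every closed point $x\in Y$.
Then $\RG(Y,\Z/p(r)_X|_Y)$ and $\RG_Y(X,\Z/p(d-r))$ are perfect complexes, and $\lambda$ puts them in perfect duality.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:B}, given the proposition]
Duality holds on $X[1/p]$ by Theorem~\ref{thm:khan} and Artin--Verdier duality for $\Z[1/p]$ \cite[II, \S 3]{ADT}.
By the localization triangles it remains to show that $\RG(Y,\Lambda(r)_X|_Y)$ and $\RG_Y(X,\Lambda(d-r))$ are perfect and dual.
This can be checked after applying $-\otimes_\Lambda\F_p$.

For a closed point $x\in Y$, Theorem~\ref{thm:A}\ref{A:dual} identifies $\RG_x(X,\Lambda(d))$ with $\RG(x,\Lambda)[-2d]$, whose cohomology is free.
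It also shows that the trace of $x\to\Spec\F_p$ in weight $0$ is a unit multiple of the usual one.
By functoriality, the trace on $\HH_x^{2d+1}$ is then a unit multiple of
\[
\HH^1(x,\Lambda)\to\HH^1(\F_p,\Lambda)\simeq\HH^3_{(p)}(\Spec\Z,\Lambda(1))\to\HH^3_c(\Spec\Z,\Lambda(1)).
\]
The first map is corestriction, which is bijective.
The last is bijective by class field theory.
So the proposition applies.
\end{proof}

We deduce the proposition from Serre duality on $Y$.
The use of the two coordinates $t,u$ is modelled on the case of $\Z_p$ \cite{Bhatt,HRW}.
The next lemma is related to the Gorenstein duality of \cite{Greenlees}.

For a finite field $k$ we have $\sA(k)=k[t,\sigma]/(t\sigma)$ after trivializing the twists.
Here $\sigma$ is the class of $p\in\Fil^1_NW(k)$.
Since $\varphi(u)=1$, the element $u$ is a nonzero multiple of $\sigma^p$.

\begin{lem}\label{lem:gor}
The complexes $\sN^i$ on $Y$ are perfect, and $u:\sN^i\to\sN^{i+p}$ is invertible for $i\ge d$.
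We have $(\Gamma_u\sN)^{d-1}\simeq\sL[-d-1]$ for a line bundle $\sL$, and the products
\[ \sN^i\otimes_{\sO_Y}(\Gamma_u\sN)^{d-1-i}\to\sL[-d-1] \]
are perfect pairings of perfect complexes.
\end{lem}
\begin{proof}
The $\sN^i$ are perfect by \ref{S:fil}, as $X$ is lci over $\Z$.
The statement about $u$ implies that the $(\Gamma_u\sN)^i$ are perfect too.
So all the remaining statements can be checked, in order, on the fibre at a closed point $x$.

Apply \S\ref{sec:def} to $R=\sO_{X,x}$, so that $c=d$ and $k$ is finite.
Consider the $G$-equivariant algebra $\sN(\sR)\otimes_{\sR/p}\sR/(T)$ over $k[s^{1/p^\infty}]$.
In each Nygaard degree it is a perfect graded module by \ref{S:fil} and \eqref{eq:pieces}, and hence is a finitely filtered complex.
By Lemma~\ref{lem:bc}, the underlying algebra is the fibre of $\sN$ at $x$, and the associated graded algebra is $(\gr_N\Prism_{k[T]})\otimes_{k[T]}k$.
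It suffices to prove the statements for the latter.

By \ref{S:p} and the Cartier isomorphism, its cohomology ring is
\[ k[\sigma]\otimes\textstyle\bigwedge(\varepsilon_1,\dots,\varepsilon_d). \]
All generators have Nygaard degree $1$; the cohomological degree is $0$ for $\sigma$ and $1$ for the $\varepsilon_i$.
Multiplication by $\sigma^p$ is invertible in Nygaard degrees $\ge d$.
Applying $\Gamma_u$ replaces $k[\sigma]$ by $(k[\sigma^{\pm1}]/k[\sigma])[-1]$.
In Nygaard degree $d-1$ this leaves the line spanned by $\sigma^{-1}\varepsilon_1\cdots\varepsilon_d$, in cohomological degree $d+1$.
The monomials give dual bases for the products into this line.
\end{proof}

Write $\Gamma\sA=\Gamma_u\Gamma_t\sA$.
As $v=tu$, this is the fibre of $\Gamma_v\sA\to\Gamma_v\sA[1/t]\times\Gamma_v\sA[1/u]$.
Let $\sA'=\bigoplus_r\sA^{r,r}$.
By \ref{S:v}, the maps $\can$ and $\varphi$ give an identification
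\begin{equation}\label{eq:diag}
\textstyle\bigoplus_r(\Gamma\sA)^{r,r}\simeq\Gamma_v\Fib(\sA'\to\sD\times\sD)\simeq\Gamma_v\Fib(\sS\to\sD).
\end{equation}
So we have a natural map, defined on all rings,
\[
\beta:(\Gamma_u\sN)^{d-1}[-1]=\Fib\big(t:(\Gamma\sA)^{d,d}\to(\Gamma\sA)^{d-1,d}\big)\to(\Gamma_v\sS)^d.
\]

\begin{lem}\label{lem:serre}
The functional $\lambda\beta:\HH^{d-1}(Y,\sL)\to\F_p$ makes $\sL$ a dualizing sheaf of $Y$.
\end{lem}
\begin{proof}
By Serre duality, $\lambda\beta$ comes from a map of line bundles $\sL\to\omega_Y$.
If this map is not invertible at a closed point $x$, it kills every element of $\HH^{d-1}_x(\sL)$ annihilated by $\m_x$.
We will find such an element on which $\lambda\beta$ is nonzero.

Let $R=\sO_{X,x}$, with residue field $k$.
For $F$ the source or target of $\beta$, consider
\[ F_T(k[T])^G\simeq F_T(\sR)^G\to F_\m(R). \]
For the source these maps are $R$-linear, so the image on cohomology is annihilated by $\m$.
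For the target the composite is an isomorphism, by Theorem~\ref{thm:local} with $r=c=d$ and $e=0$.
It therefore suffices to show that $\beta_T(k[T])^G$ is surjective on $\HH^{2d+1}$.
The map $\beta$ commutes with multiplication by the syntomic class $\xi$.
By Lemma~\ref{lem:thom} we are reduced to showing that
\[ (\Gamma_u\sN)^{-1}(k)[-1]\to(\Gamma\sA)^{0,0}(k)\to\sS^0(k) \]
is surjective on $\HH^1$.

The second arrow is surjective on $\HH^1$ because $\HH^1(\sD^0(k))=0$.
The group $\HH^1((\Gamma\sA)^{0,0}(k))$ is the cokernel of $k\to k\times k$.
It is generated by the factor coming from $\sA(k)[1/u]=k[\sigma^{\pm1}]$, on which $t$ acts by zero.
So the first arrow is surjective on $\HH^1$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
Write $A,A',N,D,S$ for the sections over $X$ of $\sA,\sA',\sN,\sD,\sS$.
For a graded module put $(M^\vee)^r=\Hom(M^{d-r},\F_p[-2d-1])$, and similarly for bigraded modules, with $(d,d)$ in place of $d$.
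By \ref{S:eq} and \ref{S:et}, we must show that each $S^r$ is perfect and that the $S$-linear map $\Gamma_vS\to S^\vee$ defined by $\lambda$ is invertible.

\emph{Step 1: the pairing for $A$.}
By \eqref{eq:diag}, $\lambda$ defines an $A$-linear map $A\to(\Gamma A)^\vee$.
The source is $t$-complete by \ref{S:compl}.
The target is $t$-complete because $\Gamma A$ is $t$-power torsion.
Modulo $t$, the map is given by the pairings
\[
N^i\otimes(\Gamma_uN)^{d-1-i}\to\RG(Y,\sL)[-d-1]\xrightarrow{\lambda\beta}\F_p[-2d].
\]
These are perfect by Lemmas~\ref{lem:gor} and~\ref{lem:serre} and Serre duality.
Hence $A\simeq(\Gamma A)^\vee$.

By Lemma~\ref{lem:gor} and properness, $N$ and $D/v=N[1/u]$ are perfect in each degree.
So is $A/v$, since $A^{i,j}$ differs from $D^j$ by finitely many components of $N$.
By biduality, the transposed map
\begin{equation}\label{eq:A}
\Gamma A\to A^\vee
\end{equation}
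is invertible modulo $v$.

\emph{Step 2: the pairing for $D$.}
Consider the triangle $(\Gamma_vA[1/t])[-1]\to\Gamma A\to\Gamma_uA$.
Modulo $v$, its last term is the fibre of $A/v\to A[1/u]/v$, which is $t$-complete.
Apply $\Hom_A(A[1/t],-)$, which kills $t$-complete modules, to \eqref{eq:A}, and restrict to diagonal bidegrees.
We find that the $D$-linear map
\begin{equation}\label{eq:D}
\Gamma_vD[-1]\to D^\vee
\end{equation}
defined by the restriction of $\lambda$ is invertible modulo $v$.

\emph{Step 3: gluing.}
Put $E=D\times D$, so that $S=A'\times_ED$ as graded algebras.
The restrictions of $\lambda$ define, by adjunction, a commutative diagram
\[
\begin{array}{ccccc}
\Gamma_v\Fib(A'\to E)&\longleftarrow&\Gamma_vE[-1]&\longrightarrow&\Gamma_v\Fib(D\to E)\\
\downarrow&&\downarrow&&\downarrow\\
(A')^\vee&\longleftarrow&E^\vee&\longrightarrow&D^\vee
\end{array}
\]
whose columns are linear over $A'$, $E$ and $D$ respectively.
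The induced map on pushouts of the rows is $\Gamma_vS\to S^\vee$.
The left column is the diagonal part of \eqref{eq:A}.
On $\Gamma_vE[-1]$, the functional $\lambda$ factors through the difference map to $\Gamma_v\Fib(D\to E)=\Gamma_vD[-1]$.
So, up to signs, the middle column is two copies of \eqref{eq:D} and the right column is one copy.
Thus $\Gamma_vS\to S^\vee$ is invertible modulo $v$.

Both sides are $v$-power torsion, the second because $S^r=0$ for $r<0$.
Hence the map is invertible.
Finally $S/v$ is perfect in each degree, so $S^r$ is perfect by induction on $r$.
\end{proof}

\section{Remarks}\label{sec:rem}

The last assertion of Theorem~\ref{thm:local} shows that the bound in Theorem~\ref{thm:A}\ref{A:pure} is attained in every positive codimension.
For \ref{A:dual}, let $Y$ be regular, flat and of finite type over $\Z$, of pure dimension $d$, with nonempty fibre at some $p\mid n$.
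Then $\delta(Y)=d$.
Let $X$ be a nonempty regular open subscheme of the reduced fibre at $p$.
At its generic points $c=1$ and $e=d-1$.
So the Gysin map of $X\to Y$ fails to be invertible for every $0\le r<\delta(Y)$.

When $n$ is invertible, \cite{Khan} also constructs traces for lci morphisms of singular schemes.
We have not extended that part of the formalism.
Our gluing argument uses Lemma~\ref{lem:costalk}, which needs regularity.
For immersions of singular schemes one has the Gysin maps of \cite{Tang,Tang2}.

No form of Gersten's conjecture is used above; for its failure with finite coefficients in ramified mixed characteristic, see \cite{Feld}.
Our results concern the \'etale topology, and we make no claim about absolute purity for motivic cohomology in mixed characteristic.

\end{document}
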